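# A superlogarithmic lower bound for the Erdős–Gyárfás function f(n,4,3)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an edge-colouring of $K_n$ in which every $K_4$ receives at least three colours must use at least $(\log n)^{10/9-o(1)}$ colours. Equivalently, such a colouring with $r$ colours has at most $2^{r^{9/10+o(1)}}$ vertices. The best previous bound was $2^{O(r)}$, due to Fox and Sudakov, and our result confirms their prediction that the growth is subexponential. The main tool is a simultaneous version of Shelah's method of splitting a branch of a tree into two indistinguishable branches.

## 1. Introduction

Let $f(n,p,q)$ be the least number of colours in an edge-colouring of $K_n$ in which every $K_p$ receives at least $q$ colours. This function was introduced by Erdős and Shelah. It was studied systematically by Erdős and Gyárfás [5], who singled out the case $f(n,4,3)$; see also the survey [4]. All logarithms are to base 2.

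### Previous results

Mubayi [10] proved that $f(n,4,3)\le 2^{O(\sqrt{\log n})}$. Conlon, Fox, Lee and Sudakov [2] proved that $f(n,p,p-1)=n^{o(1)}$ for every $p$.

In the other direction, the classical bound on multicolour Ramsey numbers gives $f(n,4,3)=\Omega(\log n/\log\log n)$. Kostochka and Mubayi [9] improved this to $\Omega(\log n/\log\log\log n)$. The best previous bound is due to Fox and Sudakov [7]:
$$f(n,4,3)=\Omega(\log n).$$
They note that their proof also gives $f(n,2a,a+1)=\Omega_a(\log n)$.

Let $g(r)$ be the largest $n$ with $f(n,4,3)\le r$. The Fox–Sudakov bound says that $g(r)\le 2^{O(r)}$, and they predicted [7, Section 4] that $g(r)$ is subexponential. Equivalently, $f(n,4,3)/\log n\to\infty$. A subexponential bound was known under the stronger hypothesis that the union of any two colour classes is 3-colourable [3].

### New results

We prove this prediction, with a power saving.

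In an edge-coloured complete graph, a **stack** is a sequence $A_1,\dots,A_k$ of disjoint nonempty vertex sets such that, for each $i<k$, all edges between $A_i$ and $A_{i+1}\cup\dots\cup A_k$ have the same colour. This colour may depend on $i$. A stack remains a stack if we delete terms or replace terms by nonempty subsets.

An **$a$-ladder** is a stack $e_1,\dots,e_a$ whose terms are edges, all of the same colour. It has $2a$ vertices and spans at most $a$ colours. In particular, a 2-ladder is a $K_4$ with at most two colours.

**Theorem 1.** For every $a\ge2$ there is a constant $C_a$ such that the following holds for all $r\ge 2$. If
$$\log n\ge C_a\,r^{9/10}(\log r)^{13/10},$$
then every $r$-colouring of the edges of $K_n$ contains an $a$-ladder.

**Corollary 2.** Fix $p\ge4$ and $\lceil p/2\rceil<q\le\binom p2$. Then
$$f(n,p,q)=\Omega_p\!\left(\frac{(\log n)^{10/9}}{(\log\log n)^{13/9}}\right).$$
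In particular, this holds for $f(n,4,3)$, for $f(n,p,p-1)$ with $p\ge4$, and for $f(n,2a,a+1)$ with $a\ge2$.

Colouring pairs of binary strings by the first coordinate in which they differ shows that $f(n,p,\lceil\log p\rceil)\le\lceil\log n\rceil$. For $p=4,5,6$, Corollary 2 therefore determines exactly which $q$ satisfy $f(n,p,q)=O(\log n)$.

Theorem 1 also applies to the linear graph codes of Alon [1]. The next corollary improves bounds of Versteegen [13], which have $\log n$ in place of $(\log n)^{10/9-o(1)}$.

**Corollary 3.** Fix a graph $H$ with a positive even number of edges.

1. If an edge-colouring of $K_n$ has the property that every copy of $H$ contains some colour an odd number of times, then it uses at least $(\log n)^{10/9-o(1)}$ colours.
2. A linear subspace of $\mathbb F_2^{E(K_n)}$ that does not contain the edge set of any copy of $H$ has at most $2^{\binom n2}/(\log n)^{10/9-o(1)}$ elements.

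### Method

The starting point is Shelah's work [12] on monochromatic sets whose consecutive differences have a prescribed order. He identifies vertices with branches of a tree. He then repeatedly replaces one branch by two twins, which have the same colours to the other chosen branches and separate within a prescribed range of levels. An averaging argument shows that the class of possible twins of a typical branch still splits at those levels.

We need many branches to split at one and the same level. Lemma 5 achieves this in a binary tree whose depth is linear in the number of branches and only logarithmic in the number of colours. If few colours are available at each level, many of the resulting twin pairs have the same colour, and they form a ladder.

A tree with few colours per level can be found whenever there is no large rainbow complete bipartite graph. (A subgraph is *rainbow* if its edges have distinct colours.) This gives the following theorem. Throughout the paper, $r\ge 2$, the colouring is $\chi$, its colours lie in $[r]=\{1,\dots,r\}$, and
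$$L=\lceil\log(r+1)\rceil .$$

**Theorem 4.** Let $a,s\ge2$ and $K=2^{15}a^4s^9L^4$. Every $r$-colouring of a complete graph on at least $2^K$ vertices contains an $a$-ladder or a rainbow $K_{s,s}$.

The corresponding step in [7] excludes a rainbow clique and requires a number of vertices exponential in $r$. The bound in Theorem 4 is quasipolynomial in $r$ for fixed $a$ and $s$. We deduce Theorem 1 from it by dependent random choice, following [7, 9].

Three other known ideas are used. Inequality (2) is a form of the Cauchy–Schwarz inequality for box norms (see [8]). Lemmas 6 and 7 adapt the greedy embedding argument of Erdős and Hajnal [6]. Lemma 8 uses the signature count of Pach, Solymosi and Tardos [11]. All of these are proved below in the forms we need.

## 2. Splitting many branches at one level

Two distinct strings in $\{0,1\}^h$ **split at level $t$** if their longest common initial segment has length $t$.

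**Lemma 5.** Let $k\ge1$ and $h\ge64kL$. Every $r$-colouring of the complete graph on $\{0,1\}^h$ contains a stack of $k$ edges that all split at the same level.

**Proof.** Suppose there is no such stack. Put $d=4k$ and $R=r+1$. Extend the colouring to the diagonal by setting $\chi(x,x)=0$, so that it takes at most $R$ values.

Consider sequences of ordered pairs $(x_1^0,x_1^1),\dots,(x_j^0,x_j^1)$ of strings, with repetitions allowed. Call such a sequence **good** if there are $\gamma_1,\dots,\gamma_{j-1}\in\{0,\dots,r\}$ such that
$$\chi(x_i^\alpha,x_{i'}^\beta)=\gamma_i\qquad\text{for all } i<i'\le j\text{ and }\alpha,\beta\in\{0,1\}.$$
A good sequence determines its *pattern* $\gamma=(\gamma_1,\dots,\gamma_{j-1})$ uniquely.

For $0\le t\le h$, consider the following experiment. Choose $w_1,\dots,w_d\in\{0,1\}^t$ independently and uniformly. Then choose $x_i^0,x_i^1\in\{0,1\}^h$ independently and uniformly among the extensions of $w_i$. Let $\Lambda_t$ be the probability that the resulting sequence of $d$ pairs is good. We bound $\Lambda_0$ from below and from above.

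*Step 1: a lower bound.* We claim that, for every nonempty $B\subseteq\{0,1\}^h$ and every $j\ge1$, a choice of $2j$ independent uniform elements of $B$ forms a good sequence with probability at least
$$p_j=R^{-2j(j-1)}.$$

This is trivial for $j=1$. Let $j\ge2$. For $x,x'\in B$ and $c\in\{0,\dots,r\}$, put
$$B_c(x,x')=\{y\in B:\chi(x,y)=\chi(x',y)=c\},\qquad b_c(x,x')=\frac{|B_c(x,x')|}{|B|}.$$
For independent uniform $x,x',y\in B$, the Cauchy–Schwarz inequality gives
$$\sum_c\mathbb E\,b_c(x,x')=\mathbb E_y\sum_c\Pr_x[\chi(x,y)=c]^2\ge\frac1R.$$
So some $c$ satisfies $\mathbb E\,b_c\ge R^{-2}$.

A sequence is good if its last $j-1$ pairs lie in $B_c(x_1^0,x_1^1)$ and themselves form a good sequence. By induction and Jensen's inequality, this has probability at least
$$p_{j-1}\,\mathbb E\,b_c^{\,2(j-1)}\ge p_{j-1}R^{-4(j-1)}=p_j.$$
This proves the claim. Since $R\le 2^L$, we obtain
$$\Lambda_0\ge R^{-2d(d-1)}>2^{-2d^2L}.\tag{1}$$

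*Step 2: a symmetrisation inequality.* For nonempty sets $B_i^0,B_i^1\subseteq\{0,1\}^h$, where $i\in[d]$, let $\Lambda\big((B_i^0,B_i^1)_{i}\big)$ be the probability that independent uniform points $x_i^\alpha\in B_i^\alpha$ form a good sequence. We claim that
$$\Lambda\big((B_i^0,B_i^1)_i\big)\le2^{-d}\sum_{\varepsilon\in\{0,1\}^d}\Lambda\big((B_i^{\varepsilon_i},B_i^{\varepsilon_i})_i\big).\tag{2}$$

Fix an index $i$, a pattern $\gamma$, and all points whose index differs from $i$. The conditions on $x_i^0$ and on $x_i^1$ are identical, and no condition involves both points. Hence there is a set $T$, possibly empty, such that the sequence is good with pattern $\gamma$ exactly when $x_i^0,x_i^1\in T$.

Let $\tau_0$ and $\tau_1$ be the densities of $T$ in $B_i^0$ and $B_i^1$. Then $\tau_0\tau_1\le(\tau_0^2+\tau_1^2)/2$. Sum this over $\gamma$ and average over the other points. We find that $\Lambda$ is at most the mean of the two values obtained by replacing $(B_i^0,B_i^1)$ by $(B_i^0,B_i^0)$ and by $(B_i^1,B_i^1)$. Doing this for $i=1,\dots,d$ in turn proves (2).

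*Step 3: a gain at every level.* Fix $t<h$ and run the experiment defining $\Lambda_t$. Let $u_i^\alpha$ be the initial segment of $x_i^\alpha$ of length $t+1$, and put
$$I=\{i\in[d]:u_i^0\ne u_i^1\}.$$
Thus $I$ indexes the pairs that split at level $t$, and it is a uniformly random subset of $[d]$.

Condition on $I$. The strings $u_i^0$ are still independent and uniform. The string $u_i^1$ is obtained from $u_i^0$ by changing the last bit if $i\in I$, and equals $u_i^0$ otherwise. So for each fixed $\varepsilon\in\{0,1\}^d$, the strings $u_1^{\varepsilon_1},\dots,u_d^{\varepsilon_d}$ are independent and uniform in $\{0,1\}^{t+1}$.

Apply (2) with $B_i^\alpha$ the set of extensions of $u_i^\alpha$, and average over these initial segments. Each of the $2^d$ terms in the sum has average $\Lambda_{t+1}$. Therefore
$$\Pr[\text{good}\mid I]\le\Lambda_{t+1}.\tag{3}$$

In a good sequence, the edges $\{x_i^0,x_i^1\}$ with $i\in I$ are disjoint. Indeed, if those with indices $i<i'$ met, then $\gamma_i=0$. This would give $x_i^0=x_{i'}^0=x_i^1$, contrary to $i\in I$. These edges therefore form a stack, and they all split at level $t$. By our assumption, every good sequence has $|I|<k=d/4$.

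Hoeffding's inequality gives $\Pr[|I|<d/4]\le e^{-d/8}\le 2^{-d/8}$. With (3), this yields
$$\Lambda_t\le2^{-d/8}\Lambda_{t+1}.$$
Since $\Lambda_h\le1$ and $h\ge16dL$, it follows that
$$\Lambda_0\le2^{-dh/8}\le2^{-2d^2L}.$$
This contradicts (1). ∎

## 3. Trees with few colours per level

An **$\ell$-tree of depth $m$** in a coloured complete graph on $V$ consists of an injection $\phi:\{0,1\}^m\to V$ and a list $S_w\subseteq[r]$ for each binary string $w$ of length less than $m$. We require that $|S_w|\le\ell$ and that
$$\chi(\phi(x),\phi(y))\in S_{x\wedge y}\qquad\text{for all }x\ne y,$$
where $x\wedge y$ is the longest common initial segment of $x$ and $y$. The tree is **uniform** if $S_w$ depends only on the length of $w$.

A single vertex is a tree of depth 0. Two disjoint $\ell$-trees of depth $t-1$ can be joined into one of depth $t$ whenever the edges between them use at most $\ell$ colours.

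We first find two large sets between which almost all edges have colours from a short list.

**Lemma 6.** Suppose there is no rainbow $K_{s,s}$. Let $X,Y$ be disjoint nonempty vertex sets, and let $0<\eta<1$. Then there are $P\subseteq X$, $Q\subseteq Y$ and $S\subseteq[r]$ with
$$|P|\ge(\eta/r)^s|X|,\qquad |Q|\ge\frac{|Y|}{s\,2^{s^2L}},\qquad |S|\le s^2,$$
such that for each $y\in Q$, at most $\eta|P|$ vertices $x\in P$ have $\chi(x,y)\notin S$.

**Proof.** For nonempty $P\subseteq X$ and $y\in Y$, call a colour $c$ *heavy* for $(P,y)$ if at least $(\eta/r)|P|$ vertices $x\in P$ have $\chi(x,y)=c$.

We try to build a rainbow $K_{s,s}$. After $j$ steps we have vertices $y_1,\dots,y_j\in Y$ and sets $P_1,\dots,P_s\subseteq X$ with the following properties:

- $|P_i|\ge(\eta/r)^j|X|$ for every $i$;
- for each $i\le s$ and $j'\le j$, all edges from $y_{j'}$ to $P_i$ have one colour, and these $sj$ colours are distinct.

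Initially $j=0$ and $P_1=\dots=P_s=X$.

Suppose that $j<s$ and that some $y\in Y$ has at least $s^2$ heavy colours for every $(P_i,y)$. For $i=1,\dots,s$ in turn, choose a heavy colour $c_i$ for $(P_i,y)$ that has not been used so far. This is possible because at most $sj+s-1<s^2$ colours have been used. Set $y_{j+1}=y$, and replace $P_i$ by $\{x\in P_i:\chi(x,y)=c_i\}$. This completes step $j+1$.

If $s$ steps were completed, we could choose $x_i\in P_i$ for each $i$. All $s^2$ colours $\chi(x_i,y_j)$ would be distinct. In particular the chosen vertices would be distinct, and they would form a rainbow $K_{s,s}$.

The process therefore stops earlier. At that point, each $y\in Y$ has an index $i$ for which the set $S$ of heavy colours for $(P_i,y)$ has size less than $s^2$. There are at most $s(r+1)^{s^2}\le s2^{s^2L}$ possible pairs $(i,S)$. Assign one such pair to each $y$. Let $Q$ be the set of vertices assigned the most popular pair $(i,S)$, and put $P=P_i$. For each $y\in Q$, the colours outside $S$ are not heavy, so together they account for at most $\eta|P|$ vertices of $P$. ∎

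**Lemma 7.** Let $s\ge2$ and $m\ge s^2L$. If an $r$-coloured complete graph has at least $2^{2sm^2}$ vertices and no rainbow $K_{s,s}$, then it contains an $s^2$-tree of depth $m$.

**Proof.** Put $D=2sm$ and $\eta=2^{-m}$. The assumptions give
$$D\ge1+\log s+s^2L\qquad\text{and}\qquad D\ge2+s(m+L).$$
We prove by induction on $t=0,\dots,m$ that every set $U$ of at least $2^{Dt}$ vertices contains an $s^2$-tree of depth $t$. The case $t=0$ is trivial.

For $t\ge1$, choose disjoint sets $X,Y\subseteq U$ of size $2^{Dt-1}$, and let $P,Q,S$ be given by Lemma 6. Then
$$|Q|\ge2^{Dt-1-\log s-s^2L}\ge2^{D(t-1)}.$$
So $Q$ contains an $s^2$-tree of depth $t-1$.

Delete from $P$ every vertex that is joined to some vertex of this tree by a colour outside $S$. At most $2^{t-1}\eta|P|\le|P|/2$ vertices are deleted. The number that remain is at least
$$|P|/2\ge2^{Dt-2-s(m+L)}\ge2^{D(t-1)}.$$
They therefore contain another $s^2$-tree of depth $t-1$. All edges between the two trees have colours in $S$, so the trees can be joined. ∎

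Next we make the lists depend only on the level.

**Lemma 8.** Let $\ell,h,m$ be positive integers with $m\ge h(\ell L+\log m)$. If a colouring contains an $\ell$-tree of depth $m$, then it contains a uniform $\ell$-tree of depth $h$.

**Proof.** Let the given tree have injection $\phi$ and lists $S_w$. Give each string $w$ of length less than $m$ the label $\lambda(w)=(|w|,S_w)$. There are at most $M=m2^{\ell L}$ possible labels, and $M^h\le2^m$ by hypothesis.

We define a set $\Sigma(w)$ of finite sequences of labels for every string $w$ of length at most $m$. If $|w|=m$, then $\Sigma(w)$ consists of the empty sequence alone. Otherwise, put
$$\Sigma(w)=\Sigma(w0)\cup\Sigma(w1)\cup\{\lambda(w)\sigma:\sigma\in\Sigma(w0)\cap\Sigma(w1)\},$$
where $\lambda(w)\sigma$ denotes $\sigma$ with the label $\lambda(w)$ placed in front.

Every label occurring in a sequence of $\Sigma(w0)\cup\Sigma(w1)$ has first coordinate greater than $|w|$. The third set is therefore disjoint from the first two, and
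$$|\Sigma(w)|=|\Sigma(w0)|+|\Sigma(w1)|.$$
Hence the set at the root has $2^m\ge M^h$ elements. There are fewer than $M^h$ sequences of length less than $h$, so some sequence at the root has length at least $h$.

We claim that if $((t_1,S_1),\dots,(t_j,S_j))\in\Sigma(w)$, then the vertices $\phi(x)$ with $x$ extending $w$ contain a uniform tree of depth $j$ whose successive level lists are $S_1,\dots,S_j$. This follows by downward induction on $|w|$. It is trivial when $|w|=m$, and immediate for sequences in $\Sigma(w0)\cup\Sigma(w1)$. For a sequence $\lambda(w)\sigma$, take the trees for $\sigma$ given by $w0$ and by $w1$, and join them using the list $S_w$.

We obtain a uniform $\ell$-tree of some depth $j\ge h$. Fixing its first $j-h$ coordinates gives one of depth $h$. ∎

**Proof of Theorem 4.** Suppose there is no rainbow $K_{s,s}$. Put
$$\ell=s^2,\qquad z=a\ell L,\qquad h=64z,\qquad m=128z^2.$$
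Then $2sm^2=2^{15}a^4s^9L^4=K$ and $m\ge s^2L$. By Lemma 7 there is an $\ell$-tree of depth $m$.

Since $z\ge16$, we have $\log m=7+2\log z\le z$. Also $\ell L\le z$. Thus
$$h(\ell L+\log m)\le2hz=m,$$
and Lemma 8 gives a uniform $\ell$-tree of depth $h$.

Identify the vertices of this tree with $\{0,1\}^h$. Since $h=64(a\ell)L$, Lemma 5 gives a stack of $a\ell$ edges that all split at the same level. By uniformity, their colours belong to one list of size at most $\ell$. So $a$ of these edges have the same colour, and they form an $a$-ladder. ∎

## 4. Proof of Theorem 1

Let $s\ge2$ be an integer to be chosen later, let $K$ be as in Theorem 4, and put $k=\lceil ar/s^2\rceil$. We show that there is an $a$-ladder whenever
$$\log n\ge2K+2+7sLk.\tag{4}$$

Suppose there is none. By Theorem 4, every set of at least $2^K$ vertices contains a rainbow $K_{s,s}$.

**Claim.** Every set $U$ of at least $2^{2K+2}$ vertices contains disjoint sets $A$ and $U'$ such that $A$ spans at least $s^2$ colours, all edges between $A$ and $U'$ have one colour, and $|U'|\ge2^{-7sL}|U|$.

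*Proof of the claim.* Choose $X\subseteq U$ of size $2^{2K+1}$ and put $Y=U\setminus X$. Then $|Y|\ge|U|/2$. Some colour, which we call red, has density at least $1/r$ between $X$ and $Y$.

Let $t=K/L$, which is an integer. Choose $t$ vertices of $Y$ independently and uniformly, and let $Z$ be their common red neighbourhood in $X$. By convexity,
$$\mathbb E|Z|\ge|X|r^{-t}\ge|X|2^{-K}=2^{K+1}.$$

Call a $2s$-element subset of $X$ *bad* if it has fewer than $2^{-6sL}|Y|$ common red neighbours in $Y$. The expected number of bad subsets of $Z$ is at most
$$|X|^{2s}\,2^{-6sLt}=2^{2s(2K+1)-6sK}\le1.$$

For some outcome, $|Z|$ therefore exceeds the number of its bad subsets by at least $2^{K+1}-1\ge2^K$. Delete one vertex from each bad subset. The remaining set has at least $2^K$ vertices, so it contains a rainbow $K_{s,s}$. The vertex set $A$ of this graph is not bad. Let $U'$ be the common red neighbourhood of $A$ in $Y$. Then
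$$|U'|\ge2^{-6sL}|Y|\ge2^{-7sL}|U|,$$
which proves the claim.

Apply the claim to the whole vertex set, then to the resulting set $U'$, and so on. By (4), it can be applied $k$ times. This produces a stack $A_1,\dots,A_k$ in which each $A_i$ spans at least $s^2$ colours.

Since $ks^2\ge ar$, some colour occurs inside at least $a$ of the sets $A_i$. Choose an edge of that colour from each of $a$ such sets. These edges form an $a$-ladder, a contradiction. So (4) suffices.

Finally, take
$$s=\max\left\{2,\left\lceil(r/L^3)^{1/10}\right\rceil\right\}.$$
The ratio $r/L^3$ is bounded below by a positive constant, so $s=\Theta((r/L^3)^{1/10})$. The right-hand side of (4) is therefore
$$O_a\!\left(s^9L^4+\frac{rL}{s}\right)=O_a\!\left(r^{9/10}L^{13/10}\right).$$
Since $L=O(\log r)$, Theorem 1 follows. ∎

## 5. Proofs of the corollaries

Fix $a$, let $n$ be large, and suppose that an $r$-colouring of $K_n$ has no $a$-ladder. Theorem 1 gives $\log n<C_ar^{9/10}(\log r)^{13/10}$. Either $r\ge(\log n)^2$ or $\log r\le2\log\log n$. In both cases,
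$$r=\Omega_a\!\left(\frac{(\log n)^{10/9}}{(\log\log n)^{13/9}}\right).\tag{5}$$

**Proof of Corollary 2.** Take $a=\lceil p/2\rceil$. Any $p$ vertices of an $a$-ladder span at most $a<q$ colours. A colouring in which every $K_p$ has at least $q$ colours therefore has no $a$-ladder, and (5) applies. ∎

**Proof of Corollary 3.** Partition $V(H)$ into blocks $B_1,\dots,B_b$ by repeating the following step. If the remaining graph has a vertex of even degree, remove it as the next block. Otherwise all remaining degrees are odd, and we remove any two vertices as the next block. In either case, the number of edges from that block to later blocks is even. Since $H$ has an even number of edges, the total number of edges inside blocks is also even.

Let $a=|V(H)|$. Given an $a$-ladder $e_1,\dots,e_a$, embed $H$ by mapping $B_i$ injectively into $e_i$. For each $i$, the edges from $B_i$ to later blocks have one colour. The edges inside blocks also have one colour. Each of these groups has even size, so every colour occurs an even number of times in this copy of $H$. A colouring as in part 1 therefore has no $a$-ladder, and (5) proves part 1.

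For part 2, let $\mathcal C$ be such a subspace. Colour each edge of $K_n$ by the coset of $\mathcal C$ containing its indicator vector. This uses at most $2^{\binom n2}/|\mathcal C|$ colours. A copy of $H$ in which every colour occurs an even number of times would belong to $\mathcal C$. So part 1 applies and gives the stated bound. ∎

**Remark.** The order of growth of $f(n,4,3)$ remains open between our bound and Mubayi's $2^{O(\sqrt{\log n})}$. We have not optimised the exponent $10/9$. The argument of Section 4 cannot by itself give an exponent greater than 2, because a rainbow $K_{s,s}$ requires $s\le\sqrt r$.

## References

[1] N. Alon, Graph-codes, *European J. Combin.* 116 (2024), 103880.

[2] D. Conlon, J. Fox, C. Lee and B. Sudakov, The Erdős–Gyárfás problem on generalized Ramsey numbers, *Proc. London Math. Soc.* 110 (2015), 1–18. arXiv:1403.0250.

[3] D. Conlon, J. Fox, C. Lee and B. Sudakov, On the grid Ramsey problem and related questions, *Int. Math. Res. Not.* (2015), 8052–8084. arXiv:1405.6587.

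[4] D. Conlon, J. Fox and B. Sudakov, Recent developments in graph Ramsey theory, in *Surveys in Combinatorics 2015*. arXiv:1501.02474.

[5] P. Erdős and A. Gyárfás, A variant of the classical Ramsey problem, *Combinatorica* 17 (1997), 459–467.

[6] P. Erdős and A. Hajnal, Ramsey-type theorems, *Discrete Appl. Math.* 25 (1989), 37–52.

[7] J. Fox and B. Sudakov, Ramsey-type problem for an almost monochromatic $K_4$, *SIAM J. Discrete Math.* 23 (2008), 155–162. arXiv:0710.5571.

[8] W. T. Gowers, Hypergraph regularity and the multidimensional Szemerédi theorem, *Ann. of Math.* 166 (2007), 897–946.

[9] A. Kostochka and D. Mubayi, When is an almost monochromatic $K_4$ guaranteed?, *Combin. Probab. Comput.* 17 (2008), 823–830.

[10] D. Mubayi, Edge-coloring cliques with three colors on all 4-cliques, *Combinatorica* 18 (1998), 293–296.

[11] J. Pach, J. Solymosi and G. Tardos, Remarks on a Ramsey theory for trees, *Combinatorica* 32 (2012), 473–482.

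[12] S. Shelah, A finite partition theorem with double exponential bound, arXiv:math/9502234 (1995).

[13] L. Versteegen, Upper bounds for linear graph codes, *Random Structures Algorithms* 66 (2025).
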